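\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{condition}{Condition}

\newcommand{\Ent}{{\rm Ent}}
\newcommand{\var}{{\rm Var}}
\newcommand{\cov}{{\rm Cov}}
\newcommand{\ep}{{\mathbb E}}
\newcommand{\pr}{{\mathbb P}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\one}{{\mathbf 1}}

\title{Log-Sobolev inequalities for zero-range and exclusion processes on arbitrary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract} \noindent
We study zero-range processes with site-dependent rates using Johnson's variant of the Bakry--\'Emery argument, in which entropy production is replaced by a one-sided Bregman functional. Under the conditions of Landim, Sethuraman and Varadhan, we prove that the log-Sobolev and modified log-Sobolev constants have the same order as those of a single particle, uniformly over weighted graphs and particle numbers. For uniformly increasing rates we obtain a lower bound with the optimal factor. This extends results of Dai Pra and Posta, Caputo and Posta, and Hermon and Salez. We also determine, up to a universal factor, how the log-Sobolev constant of the coloured exclusion process depends on the colour profile, answering a question of Salez.
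\end{abstract}

\section{Introduction and main results}

Aldous' conjecture, proved by Caputo, Liggett and Richthammer \cite{clr}, implies that on any weighted graph the exclusion process has the spectral gap of a single random walker. Hermon and Salez \cite{hsgap} found a counterpart for the zero-range process, whose gap is at least that of one walker times that of the mean-field process. The corresponding problem for entropy is harder, since modified log-Sobolev inequalities do not transfer under comparison of Dirichlet forms (see the discussion in \cite[Section 2.3]{salez}). Sharp results for the zero-range process have concerned complete graphs and boxes in $\Z^d$, with separate methods for each. Here we solve the problem on every weighted graph.

Our starting point is an idea of Johnson \cite{johnson}, concerning birth and death chains with constant birth rate. The usual Bakry--\'Emery argument \cite{bakry,cdp} differentiates the entropy production along the semigroup. Johnson differentiates only a one-sided part of it, built from the Bregman divergence
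$$ A(u,v) := u \log (u/v) - u + v \geq 0, $$
and compares the result with the full entropy production. This gives an inequality of the type found by Wu \cite{wu} for Poisson measures (see also \cite{chafai}). We show that the conservative analogue of this inequality can be transferred to any geometry.

Let $X$ be a set of $n \geq 2$ sites, and let $Q(x,y)$ be the rates of an irreducible Markov chain on $X$ with invariant law $\nu$. Write $\DD(u,v) = \sum_{x,y} \nu(x) Q(x,y) u(x)(v(x) - v(y))$ and $\DD(u) = \DD(u,u)$. The modified log-Sobolev and log-Sobolev constants of one particle are
\begin{equation} \label{eq:consts}
\alpha(Q) = \inf_u \frac{\DD(u, \log u)}{\Ent_\nu(u)}, \qquad \rho(Q) = \inf_u \frac{\DD(\sqrt u)}{\Ent_\nu(u)},
\end{equation}
where $u$ is positive and non-constant, and $\Ent_\nu(u) = \nu(u \log u) - \nu(u) \log \nu(u)$.

\begin{definition}
Fix rates $r_x : \Z_+ \to [0,\infty)$ vanishing only at $0$. The zero-range process with $m \geq 1$ particles has state space $\Omega_m = \{ \eta \in \Z_+^X : \sum_x \eta_x = m \}$ and generator
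$$ L f(\eta) = \sum_{x,y} r_x(\eta_x) Q(x,y) \left( f(\eta - e_x + e_y) - f(\eta) \right). $$
Writing $r_x(k)! = r_x(1) \cdots r_x(k)$, its invariant law is
\begin{equation} \label{eq:mu}
\mu_m(\eta) = \frac{1}{Z(m)} \prod_x \frac{\nu(x)^{\eta_x}}{r_x(\eta_x)!}.
\end{equation}
We define $\alpha_{\rm ZR}$ and $\rho_{\rm ZR}$ as in \eqref{eq:consts}, using $\mu_m$ and $\EE(f,g) = -\mu_m(f Lg)$.
\end{definition}

We use two conditions on the rates. The first is the condition of \cite{cdp,johnson} for the mass functions proportional to $1/r_x(k)!$. The second is the standard assumption of Landim, Sethuraman and Varadhan \cite{lsv}, imposed uniformly over sites. It allows non-monotone rates.

\begin{condition}[$c$-log-concavity] \label{cond:clc}
For some $c>0$, $r_x(k+1) - r_x(k) \geq c$ for all $x$ and $k \geq 0$.
\end{condition}

\begin{condition}[LSV] \label{cond:lsv}
For some $a \geq 1$ and integer $\ell \geq 1$, for all $x$ and $k \geq 0$,
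$$ |r_x(k+1) - r_x(k)| \leq a, \qquad r_x(k+\ell) - r_x(k) \geq 1/a, \qquad r_x(k) \geq k/a. $$
\end{condition}

For $f$ on $\Omega_m$ and $\zeta \in \Omega_{m-1}$, write $f^\zeta(x) = f(\zeta + e_x)$. With $R(m) = Z(m-1)/Z(m)$, the analogue of Johnson's functional is
\begin{equation} \label{eq:Psi}
\Psi(f) := R(m) \sum_{\zeta} \mu_{m-1}(\zeta) \sum_x \nu(x) A\left( f^\zeta(x), \nu(f^\zeta) \right) = R(m) \sum_{\zeta} \mu_{m-1}(\zeta) \Ent_\nu(f^\zeta).
\end{equation}
Our main results are the next two theorems.

\begin{theorem}[Conservative Wu inequality] \label{thm:wu}
Let $f$ be a positive function on $\Omega_m$.
\begin{enumerate}
\item[(a)] Under Condition \ref{cond:clc}, $\Ent_{\mu_m}(f) \leq \Psi(f)/c$.
\item[(b)] Under Condition \ref{cond:lsv}, if $\nu$ is uniform then $\Ent_{\mu_m}(f) \leq C \Psi(f)$, where $C$ depends only on $a$ and $\ell$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Reduction to one particle] \label{thm:main} For all $m \geq 1$:
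\begin{enumerate}
\item[(a)] Under Condition \ref{cond:clc}, $\alpha_{\rm ZR} \geq c\, \alpha(Q)$ and $\rho_{\rm ZR} \geq c\, \rho(Q)$.
\item[(b)] Under Condition \ref{cond:lsv}, if $\nu$ is uniform (for example if $Q$ is symmetric) then
$$ C^{-1} \alpha(Q) \leq \alpha_{\rm ZR} \leq a^3 \alpha(Q), \qquad C^{-1} \rho(Q) \leq \rho_{\rm ZR} \leq a^3 \rho(Q), $$
where $C$ depends only on $a$ and $\ell$.
\end{enumerate}
\end{theorem}

\begin{remark} These statements relate to earlier work as follows.
\begin{enumerate}
\item Theorem \ref{thm:wu}(a) is sharp. If $r_x(k) = ck$ then equality holds for every $f(\eta) = \prod_x u(x)^{\eta_x}$, just as exponentials are extremal in \cite{johnson}. The same functions show that the factor $c$ in Theorem \ref{thm:main}(a) is optimal for every $Q$ and $m$.
\item On the complete graph, Caputo and Posta \cite{cp} proved a uniform modified log-Sobolev inequality under Condition \ref{cond:lsv} when $r_x$ does not depend on $x$, and proposed extending it to inhomogeneous rates. For increments in $[c,a]$ this was done by Caputo, Dai Pra and Posta \cite{cdp} when $a < 2c$, and by Hermon and Salez \cite{hsent} in general. Caputo, M\"unch and Salez \cite{cms} removed the upper bound on the increments by a coupling method. These three papers need monotone rates. To our knowledge, the lower bound on $\alpha_{\rm ZR}$ in Theorem \ref{thm:main}(b) is new even on the complete graph.
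\item On a box in $\Z^d$, $\rho(Q)$ has the order of the inverse square of the side length. We therefore recover the diffusive log-Sobolev inequality of Dai Pra and Posta \cite{dp}, and its inhomogeneous version studied by Jankowski \cite{jankowski}.
\item On a general graph, the comparison in \cite{hsgap} bounds $\rho_{\rm ZR}$ below by the gap of $Q$ times the mean-field log-Sobolev constant. This loses a factor $\log n$ on boxes and hypercubes, whereas Theorem \ref{thm:main}(b) always has the correct order.
\item The one-sided functional is needed. Entropy need not be convex in time under Condition \ref{cond:clc} \cite{cdp}, so the usual Bakry--\'Emery argument does not apply, as pointed out in \cite{hsent}.
\item We never assume that $Q$ is reversible. We have not proved part (b) for general $\nu$.
\end{enumerate}
\end{remark}

The divergence $A$ also appears in our treatment of exclusion. Let $Q$ be symmetric, and let $\kappa$ be a list of at least two positive integers with sum $n$. The $\kappa$-coloured exclusion process acts on colourings of $X$ having $\kappa_i$ sites of colour $i$, and exchanges the colours of each pair $\{x,y\}$ at rate $Q(x,y)$. Write $\rho_{\rm EX}(\kappa)$ for its log-Sobolev constant. Salez \cite[Question 1]{salez} asked how this depends on $\kappa$. The answer involves a restricted one-particle constant.

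\begin{theorem}[Coloured exclusion] \label{thm:ex}
Let $k = \min_i \kappa_i$, and let $\rho_k(Q)$ be the infimum of $\DD(\sqrt u)/\Ent_\nu(u)$ over positive non-constant $u$ with $\max u \leq (n/k)\, \nu(u)$. Then, for a universal constant $C$,
$$ C^{-1} \rho_k(Q) \leq \rho_{\rm EX}(\kappa) \leq 16\, \rho_k(Q). $$
In particular $\rho_{\rm EX}(\kappa)$ has the same order as the two-colour constant $\rho_{\rm EX}(k,n-k)$.
\end{theorem}

On the complete graph the order of $\rho_{\rm EX}(\kappa)$ was found by Lee and Yau \cite{leeyau} for two colours and by Salez \cite{salez} in general (see also \cite{bristiel}). Other graphs can be compared with the complete graph using the octopus inequality of \cite{clr}, as in \cite{ak,hsip} and the recent papers \cite{alon,hks}. At best, such a comparison gives a lower bound of order ${\rm gap}(Q)/\log(n/k)$, which on cycles and hypercubes is too small by a factor of order $\log(n/k)$.

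Section \ref{sec:chain} collects some identities, and Sections \ref{sec:proofa}--\ref{sec:proofb} prove Theorem \ref{thm:wu}. We deduce Theorem \ref{thm:main} in Section \ref{sec:conseq}, and prove Theorem \ref{thm:ex} in Section \ref{sec:ex}.

\section{Entropy and the zero-range Markov chain} \label{sec:chain}

We use three standard facts, valid for any probability measure $\nu$ on a finite set:
\begin{eqnarray}
\Ent_\nu(u) & = & \min_{v > 0} \nu \left( A(u,v) \right), \label{eq:min} \\
\nu(uh) & \leq & \Ent_\nu(u) + \nu(u) \log \nu(e^h), \label{eq:var} \\
\Ent_\nu(e^h)/\nu(e^h) & = & \int_0^1 t \, \var_{\nu_t}(h) \, dt, \qquad \mbox{where } \nu_t \propto e^{th} \nu. \label{eq:tilt}
\end{eqnarray}
From \eqref{eq:mu}, for $\zeta \in \Omega_{m-1}$,
\begin{equation} \label{eq:balance}
\mu_m(\zeta + e_x) \, r_x(\zeta_x + 1) = R(m) \, \mu_{m-1}(\zeta) \, \nu(x).
\end{equation}
Hence, writing $T(\eta) = \sum_x r_x(\eta_x)$,
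\begin{eqnarray}
\mu_m(Tf) & = & R(m) \sum_\zeta \mu_{m-1}(\zeta) \, \nu(f^\zeta), \label{eq:T} \\
\EE(f,g) & = & R(m) \sum_\zeta \mu_{m-1}(\zeta) \, \DD(f^\zeta, g^\zeta). \label{eq:dir}
\end{eqnarray}
In particular $R(m) = \mu_m(T)$. The decomposition \eqref{eq:dir} also underlies \cite{hsgap}.

\section{Proof of the sharp inequality, Theorem \ref{thm:wu}(a)} \label{sec:proofa}

\begin{proof}
The inequality depends on $Q$ only through $\nu$, so we may take $Q(x,y) = \nu(y)$. Let $f_t = e^{tL} f$ and, as in \cite{johnson}, put $\Theta(t) = \Ent_{\mu_m}(f_t)$ and $\psi(t) = \Psi(f_t)$. Write $h_t^\zeta = \log (f_t^\zeta/\nu(f_t^\zeta))$. This process is reversible, so \eqref{eq:dir} gives
\begin{equation} \label{eq:theta}
\Theta'(t) = - R(m) \sum_{\zeta,x} \mu_{m-1}(\zeta) \nu(x) \left( f_t^\zeta(x) - \nu(f_t^\zeta) \right) h_t^\zeta(x),
\end{equation}
where every summand is non-negative. Differentiating \eqref{eq:Psi},
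\begin{equation} \label{eq:psi}
\psi'(t) = R(m) \sum_\zeta \mu_{m-1}(\zeta) \, \nu \left( (Lf_t)^\zeta \, h_t^\zeta \right).
\end{equation}
Adding a particle at $x$ raises the rate there by $\Delta_x(\zeta) = r_x(\zeta_x+1) - r_x(\zeta_x)$ and changes no other rate. Therefore
\begin{equation} \label{eq:commute}
(Lf)^\zeta(x) = \sum_{y,z} r_y(\zeta_y) \nu(z) \left( f^{\zeta - e_y + e_z}(x) - f^\zeta(x) \right) - \Delta_x(\zeta) \left( f^\zeta(x) - \nu(f^\zeta) \right).
\end{equation}
(This is the generator form of the tagged particle coupling used in \cite{hsent}.) We substitute \eqref{eq:commute} in \eqref{eq:psi}.

Let $\Phi(\zeta) = \Ent_\nu(f_t^\zeta)$. By \eqref{eq:var}, $\nu(f_t^{\zeta'} h_t^\zeta) \leq \Phi(\zeta')$ for all $\zeta'$, with equality when $\zeta' = \zeta$. So the first term of \eqref{eq:commute} contributes at most $R(m) \mu_{m-1}(L\Phi) = 0$. Since $\Delta_x \geq c$, comparison with \eqref{eq:theta} shows that the second term contributes at most $c \Theta'(t)$. Thus $\psi'(t) \leq c \Theta'(t)$. Both $\psi$ and $\Theta$ vanish at infinity, and integrating gives $c \Theta(0) \leq \psi(0)$.
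\end{proof}

\section{The LSV condition} \label{sec:lsv}

In this section and the next we assume Condition \ref{cond:lsv}, and all constants depend only on $a$ and $\ell$. Note that $k/a \leq r_x(k) \leq ak$. We relate Condition \ref{cond:lsv} to Condition \ref{cond:clc} in two ways. The first is a variant of a smoothing argument in \cite{cp}.

\begin{lemma} \label{lem:perturb}
There are rates $\tilde r_x$ satisfying Condition \ref{cond:clc} with $c_0 = 1/(2a^3\ell)$ such that $a^{-\ell} \leq r_x(k)!/\tilde r_x(k)! \leq a^\ell$ for all $k$.
\end{lemma}
\begin{proof}
Drop the index $x$. For $k \geq 1$ let $b(k) = \log(r(k)/k)$, so $|b| \leq \log a$, and put
$$ \tilde r(k) = k \exp \Big( \frac1\ell \sum_{j=0}^{\ell-1} b(k+j) \Big) \geq k/a. $$
The bound on factorials holds because $|\sum_{i=1}^k (b(i+j) - b(i))| \leq 2j \log a$. By Bernoulli's inequality,
$$ \left( \frac{\tilde r(k+1)}{\tilde r(k)} \right)^\ell = \left( 1 + \frac1k \right)^\ell \frac{k}{k+\ell} \, \frac{r(k+\ell)}{r(k)} \geq 1 + \frac{1}{a^2 k}. $$
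Hence $\tilde r(k+1) - \tilde r(k) \geq \tilde r(k)/(2a^2 k \ell) \geq c_0$ for $k \geq 1$. Finally $\tilde r(1) \geq 1/a \geq c_0$.
\end{proof}

We draw two conclusions by the Holley--Stroock argument \cite{holley}. By \eqref{eq:Psi} and \eqref{eq:min}, replacing $r$ by $\tilde r$ changes each of $Z(m) \Ent_{\mu_m}(f)$ and $Z(m) \Psi(f)$ by a factor at most $a^{\ell n}$. So Theorem \ref{thm:wu}(a) gives
\begin{equation} \label{eq:small}
\Ent_{\mu_m}(f) \leq c_0^{-1} a^{2 \ell n} \Psi(f).
\end{equation}
Next, \cite{johnson} shows that $\var_V(g) \leq c^{-1} \sum_k V(k) (g(k+1) - g(k))^2$ for any positive mass function $V$ on $\Z_+$ such that $V(k-1)/V(k)$ has increments at least $c$, where $V(-1)=0$. Apply this to $V(k) \propto z^k/\tilde r_x(k)!$, with $c = c_0/z$. If $\pr(\xi_x = k) \propto z^k/r_x(k)!$, it follows that
\begin{equation} \label{eq:poinc}
\var \, g(\xi_x) \leq C z \, \ep \left( g(\xi_x+1) - g(\xi_x) \right)^2 \qquad \mbox{for all } z > 0.
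\end{equation}

The second relation is that a large block of sites behaves like one $c$-log-concave site. For $B \subseteq X$, let $\nu_B$ be uniform on $B$. Let $Z_B$, $R_B$ and $T_B$ be the quantities $Z$, $R$ and $T$ for the system $(B,\nu_B)$, with $R_B(0) = 0$. Then $Z_B(N) = 1/R_B(N)!$, and $N/a \leq R_B(N) \leq aN$ by \eqref{eq:T}.

\begin{lemma} \label{lem:block}
There are constants $K$ and $c_1 > 0$ such that $R_B(N+1) - R_B(N) \geq c_1$ whenever $|B| \geq K$ and $N \geq 0$.
\end{lemma}
\begin{proof}
Otherwise there is a sequence of systems with the same $a$ and $\ell$, and of integers $N$, along which $s = |B| \to \infty$ and $\limsup (R_B(N+1) - R_B(N)) \leq 0$. We may assume that $N$ is constant or tends to infinity.

Suppose that $N$ is constant. We have $j! Z_B(j) = \ep \prod_x \eta_x!/r_x(\eta_x)!$, where $\eta$ counts $j$ independent uniform sites of $B$. The product is at most $a^j$, and for fixed $j$ the sites are distinct with probability tending to one. So $j! Z_B(j) = \theta^j + o(1)$, where $\theta = s^{-1} \sum_{x \in B} 1/r_x(1) \in [1/a,a]$. The increment is then $1/\theta + o(1)$, a contradiction.

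Suppose that $N \to \infty$. Take independent $\xi_x$ as in \eqref{eq:poinc}, with $z$ chosen so that $S = \sum_{x \in B} \xi_x$ has mean $N$, and let $\sigma^2 = \var \, S$. The identity $\ep [r_x(\xi_x) g(\xi_x)] = z \ep g(\xi_x+1)$ gives
$$ \ep \, r_x(\xi_x) = z, \qquad \var \, r_x(\xi_x) \leq az, \qquad \cov(r_x(\xi_x), \xi_x) = z. $$
Hence $z/a \leq \ep \xi_x \leq az$ and $\var \, \xi_x \geq z/a$. By \eqref{eq:poinc}, $\var \, \xi_x \leq Cz$ and $\ep(\xi_x - \ep \xi_x)^4 \leq C(z+z^2)$. Thus $\sigma^2$, $sz$ and $N$ have the same order. The Lyapunov ratio is $O(1/N + 1/s)$, so the characteristic function $\chi(t)$ of $(S-N)/\sigma$ tends to $e^{-t^2/2}$.

For $\varphi(\theta) = \ep e^{i\theta \xi_x}$, the same identity and Cauchy--Schwarz give
$$ z^2 |e^{i\theta} - 1|^2 |\varphi(\theta)|^2 = \left| \ep \left[ (r_x(\xi_x) - z)(e^{i\theta \xi_x} - \varphi(\theta)) \right] \right|^2 \leq az \left( 1 - |\varphi(\theta)|^2 \right). $$
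So $|\varphi(\theta)|^2 \leq (1 + z|e^{i\theta}-1|^2/a)^{-1}$. For $s \geq 4$ and $|t| \leq \pi \sigma$, it follows that
$$ |\chi(t)| \leq (1 + t^2/(Cs))^{-s/2} \leq (1 + t^2/(4C))^{-2}. $$
Now $p_j := \pr(S = N+j) = (2\pi\sigma)^{-1} \int_{-\pi\sigma}^{\pi\sigma} e^{-ijt/\sigma} \chi(t) \, dt$, and dominated convergence yields
$$ \sigma p_0 \to (2\pi)^{-1/2}, \qquad \sigma^2 (p_1 - p_{-1}) \to 0, \qquad \sigma^3 (p_1 - 2p_0 + p_{-1}) \to -(2\pi)^{-1/2}. $$
Therefore $R_B(N+1)/R_B(N) = p_0^2/(p_1 p_{-1}) = 1 + (1+o(1))/\sigma^2$. Since $R_B(N) \geq N/a \geq \sigma^2/C$, we again have a contradiction.
\end{proof}

\section{Proof of the general inequality, Theorem \ref{thm:wu}(b)} \label{sec:proofb}

We follow the two-scale strategy that Grunewald, Otto, Villani and Westdickenberg \cite{govw} used for continuous spins, with Theorem \ref{thm:wu}(a) in place of the Bakry--\'Emery criterion.

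\begin{proof}
By \eqref{eq:small} we may assume that $n \geq 2K$. Partition $X$ into blocks $B$ with $K \leq |B| < 2K$, and let $N = (N_B)$ list their particle numbers. The law of $N$ has the form \eqref{eq:mu}, with weights $\nu(B)$, rates $R_B$ and the same constant $Z(m)$. Given $N$, the blocks are independent zero-range systems. Writing $\bar f(N) = \mu_m(f \mid N)$,
$$ \Ent_{\mu_m}(f) = \mu_m \left[ \Ent(f \mid N) \right] + \Ent_{\mu_m}(\bar f). $$

{\em Entropy within blocks.} Tensorize, apply \eqref{eq:small} in each block, and use \eqref{eq:balance}. Since $\sum_B \nu(B) \Ent_{\nu_B}(u) \leq \Ent_\nu(u)$, we obtain
\begin{equation} \label{eq:within}
\mu_m \left[ \Ent(f \mid N) \right] \leq C R(m) \sum_\zeta \mu_{m-1}(\zeta) \sum_B \nu(B) \Ent_{\nu_B}(f^\zeta) \leq C \Psi(f).
\end{equation}

{\em A covariance bound.} Each function $x \mapsto T_B(\zeta + e_x)$ has oscillation at most $2a$. By \eqref{eq:small}, \eqref{eq:tilt} and \eqref{eq:T} in the block $B$, for all real $t$,
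$$ \Ent(e^{tT_B} \mid N) \leq C t^2 \mu_m(T_B e^{tT_B} \mid N) \leq C t^2 R_B(N_B) \, \mu_m(e^{tT_B} \mid N). $$
Herbst's argument gives $\log \mu_m(e^{t(T_B - R_B(N_B))} \mid N) \leq C t^2 R_B(N_B)$. Now apply \eqref{eq:var}, conditionally on $N$, with $h = \sum_B t_B (T_B - R_B(N_B))$. Using independence and optimizing each $t_B$,
\begin{equation} \label{eq:cov}
\sum_{B : N_B > 0} \frac{\cov(f, T_B \mid N)^2}{R_B(N_B) \bar f(N)} \leq C \, \Ent(f \mid N).
\end{equation}

{\em Entropy between blocks.} For a list $N'$ of block numbers with sum $m-1$, put
$$ F(N',B) = \mu_{m-1} \left( \nu_B(f^\zeta) \mid N' \right), \qquad v(N') = \sum_B \nu(B) F(N',B). $$
With $N = N' + e_B$, Equation \eqref{eq:T} in the block $B$ gives
\begin{equation} \label{eq:F}
F(N',B) = \frac{\mu_m(f T_B \mid N)}{R_B(N_B)} = \bar f(N) + \frac{\cov(f,T_B \mid N)}{R_B(N_B)}.
\end{equation}
In particular $\bar f(N)/F(N',B) \in [a^{-2},a^2]$. Whenever $u/u' \in [a^{-2},a^2]$,
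\begin{equation} \label{eq:triangle}
A(u,v) \leq C A(u',v) + C (u-u')^2/u \qquad \mbox{for all } v > 0.
\end{equation}
To see this, take $u' = 1$ by homogeneity. For $v \in [a^{-2}/2, 2a^2]$, both $A(u,v)$ and $A(1,v)$ are comparable to the squared difference of their arguments. For other $v$, the ratio $A(u,v)/A(1,v)$ is continuous and stays bounded as $v \to 0$ or $\infty$.

By Lemma \ref{lem:block}, Theorem \ref{thm:wu}(a) applies to $\bar f$. Together with \eqref{eq:min}, it gives
$$ \Ent_{\mu_m}(\bar f) \leq \frac{R(m)}{c_1} \sum_{N',B} \mu_{m-1}(N') \nu(B) \, A \left( \bar f(N'+e_B), v(N') \right). $$
Apply \eqref{eq:triangle} with $u' = F(N',B)$. By Jensen's inequality for the jointly convex function $A$, the first resulting sum is at most $C\Psi(f)$. By \eqref{eq:F}, and \eqref{eq:balance} for the law of $N$, the second is a constant times the mean of the left side of \eqref{eq:cov}. This is at most $C \Psi(f)$ by \eqref{eq:within}.
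\end{proof}

\section{Consequences of Theorem \ref{thm:wu}} \label{sec:conseq}

\subsection{Reduction to one particle}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Applying \eqref{eq:consts} to each $f^\zeta$ in \eqref{eq:dir} gives
$$ \EE(f,\log f) \geq \alpha(Q) \Psi(f), \qquad \EE(\sqrt f, \sqrt f) \geq \rho(Q) \Psi(f). $$
The lower bounds now follow from Theorem \ref{thm:wu}.

For the upper bounds, take $u = e^h$ on $X$ and $f = e^S$, where $S(\eta) = \sum_x h(x) \eta_x$. Each $f^\zeta$ is a multiple of $u$. By \eqref{eq:T}, \eqref{eq:dir} and $T \leq am$,
$$ \frac{\EE(f,\log f)}{\mu_m(f)} \leq am \frac{\DD(u,\log u)}{\nu(u)}, \qquad \frac{\EE(\sqrt f,\sqrt f)}{\mu_m(f)} \leq am \frac{\DD(\sqrt u)}{\nu(u)}. $$
It remains to show that $\Ent_{\mu_m}(f)/\mu_m(f) \geq m a^{-2} \Ent_\nu(u)/\nu(u)$. Tilting $\mu_m$ by $e^{tS}$ replaces $\nu$ by $\nu_t$ in \eqref{eq:mu}. So by \eqref{eq:tilt} it suffices to prove $\var_{\mu_m}(S) \geq m a^{-2} \var_\nu(h)$ for arbitrary $\nu$.

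Assume that $\nu(h) = 0$, and let $Y(\eta) = \sum_x h(x) r_x(\eta_x)$. By \eqref{eq:balance},
$$ \mu_m(Y) = 0, \qquad \mu_m(YS) = R(m) \nu(h^2), \qquad \mu_m(Y^2) \leq a R(m) \nu(h^2). $$
Cauchy--Schwarz gives $\var_{\mu_m}(S) \geq R(m) \nu(h^2)/a \geq m a^{-2} \nu(h^2)$.
\end{proof}

\subsection{Decay of entropy}

Under Condition \ref{cond:lsv} with $\nu$ uniform, comparison with the multinomial law gives $\mu_m(\eta) \geq (a^2 n)^{-m}$. So from any initial state, the relative entropy at time $t$ is at most $e^{-\alpha(Q)t/C} m \log(a^2 n)$. By Pinsker's inequality, the total variation distance to equilibrium is at most $1/4$ once
$$ t \geq C \alpha(Q)^{-1} \log \left( 8 m \log (a^2 n) \right). $$

\section{Extension to the coloured exclusion process} \label{sec:ex}

For exclusion we have no analogue of \eqref{eq:commute}. Instead we use the chain rule, whose terms resemble the Bregman functional that in \cite[Section 8.2]{johnson} is the rate at which a death process dissipates entropy. We remove sites in random order, as in the martingale method of \cite{leeyau}. The main work is to compare a sum of Bregman terms over the surviving sites with a sum over all of $X$.

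In this section $C$ is universal, $\nu$ is uniform on $X$, and $\mu$ is uniform on colourings $\sigma$. We write
$$ p = k/n \leq 1/2, \qquad \Lambda = \log(1/p), \qquad \tau = 1/\rho_k(Q). $$
Let $P_t$ be the semigroup of one particle, and let $U_t = \int_0^\infty e^{-s} P_{st} \, ds$ be its resolvent. Given a positive density $f$ with respect to $\mu$, put
$$ d(x,y) = \mu \Big[ \big( \sqrt{f(\sigma^{xy})} - \sqrt{f(\sigma)} \big)^2 \Big], \qquad H = \sum_{x,y} Q(x,y) d(x,y), $$
where $\sigma^{xy}$ has the colours at $x$ and $y$ exchanged. The Dirichlet form of $\sqrt f$ is $H/4$. We will use
\begin{equation} \label{eq:half}
A(u,v) \leq (u-v)^2/v, \qquad A(u,v) \leq 8 A \left( (u+v)/2, v \right).
\end{equation}
The first bound is $\log s \leq s-1$. The second follows from $A(v+h,v) = h^2 \int_0^1 (1-s)(v+sh)^{-1} ds$, directly if $u \geq v$, and together with the first bound if $u < v$.

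\subsection{One-particle estimates}

\begin{lemma} \label{lem:one}
\begin{enumerate}
\item[(i)] For all $g$, $\var_\nu(g) \leq \tau \DD(g)/2$.
\item[(ii)] If $0 \leq g \leq 1$ and $\nu(g>0) \leq s \leq 1/2$, then $\nu(g=1) \min\{\log(1/s), \Lambda\} \leq 3\tau \DD(g)$.
\item[(iii)] If $p^3 \leq u \leq 1$, then $\Ent_\nu(u) \leq C \tau \DD(\sqrt u)$.
\item[(iv)] If $0 < \gamma \leq 1$ and $t = \tau/(\Lambda \gamma^2)$, then $U_t(x,y) \leq 2/n + 4\gamma$ for all $x,y$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Take $u = (1+\epsilon g)^2$ in the definition of $\rho_k(Q)$ and let $\epsilon \to 0$.

(ii) By (i), $\nu(g=1) \leq \nu(g^2) \leq 2 \var_\nu(g) \leq \tau \DD(g)$. The function $u = \max\{g^2,p\}$ satisfies $\max u \leq \nu(u)/p$ and $\nu(u) \leq 2\max\{s,p\}$. Hence
$$ \tau \DD(g) \geq \Ent_\nu(u) \geq \nu(g=1) A(1,\nu(u)) \geq \nu(g=1) \left( \min\{\log(1/s),\Lambda\} - 2 \right). $$
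Combining the two bounds gives the claim.

(iii) We use a standard dyadic truncation. Let $g = \sqrt{u/\nu(u)} \leq p^{-3/2}$; we must show that $\nu(A(g^2,1)) \leq C\tau\DD(g)$. Where $g < 4$ we have $A(g^2,1) \leq 25(g-1)^2$, and $\nu((g-1)^2) \leq 2\var_\nu(g) \leq \tau \DD(g)$. Where $2^{j+1} \leq g < 2^{j+2}$ with $j \geq 1$, we have $A(g^2,1) \leq Cj4^j$, and $g_j := \min\{(2^{-j}g - 1)_+, 1\}$ equals $1$. Only indices with $j \log 4 \leq 3\Lambda$ occur, and $\nu(g_j > 0) \leq 4^{-j}$. By (ii), these regions contribute at most $C\tau \sum_j 4^j \DD(g_j) \leq C\tau \DD(g)$.

(iv) The mass function $\varphi = U_t(x,\cdot)$ satisfies $\varphi(y) + t\sum_z Q(y,z)(\varphi(y) - \varphi(z)) = \one_{\{y=x\}}$. Let $g = (\varphi - 2/n - \gamma)_+$, and suppose that $M = \max g > 0$. Multiplying by $g(y)$ and summing gives $tn\DD(g) \leq tn\DD(\varphi,g) \leq M$. Also $\nu(g>0) \leq 1/(2+n\gamma)$, and $\log(2+n\gamma) \geq \gamma \log(1+n) \geq \gamma\Lambda$ by concavity. Applying (ii) to $g/M$ gives $\gamma \Lambda/n \leq 3\tau/(tnM)$, that is $M \leq 3\gamma$.
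\end{proof}

\subsection{Lipschitz extension and random subsets}

The octopus inequality \cite[Theorem 2.3]{clr}, applied to $\sqrt f$, states that for any site $z$ and weights $q_x \geq 0$,
$$ \sum_{x,y \neq z} q_x q_y d(x,y) \leq 2 \Big( \sum_{x \neq z} q_x \Big) \sum_{x \neq z} q_x d(z,x). $$
Adding the terms involving $z$, every probability vector $q$ on $X$ satisfies
\begin{equation} \label{eq:octopus}
\sum_{x,y} q_x q_y d(x,y) \leq 2 \sum_x q_x d(z,x).
\end{equation}
Call a map $G$ from a subset of $X$ to a Euclidean space {\em Lipschitz} if $|G_x - G_y|^2 \leq d(x,y)$ on its domain. Part (i) below is the doubling argument of \cite{ak,hsip,hks}. Part (ii) is the minimax proof of Kirszbraun's theorem, in the spirit of Ball \cite{ball}.

\begin{lemma} \label{lem:oct}
\begin{enumerate}
\item[(i)] For all $t > 0$, $\sum_{x,y} U_t(x,y) d(x,y) \leq tH$.
\item[(ii)] A Lipschitz map on a non-empty set $B \subseteq X$ has a Lipschitz extension to $X$, with values in the convex hull of its range.
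\item[(iii)] For all $x,y$, $d(x,y) \leq \tau H$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $H_t = \sum_{x,y} P_t(x,y) d(x,y)$. Taking $q = P_t(z,\cdot)$ in \eqref{eq:octopus} and summing over $z$ gives $H_{2t} \leq 2H_t$. So $H_t \leq \lim_j 2^j H_{t/2^j} = tH$, and we integrate.

(ii) It suffices to add one site $z$. Let $\xi$ range over the convex hull and $q$ over probability vectors on $B$. By the minimax theorem,
$$ \min_\xi \max_q \sum_x q_x \left( |\xi - G_x|^2 - d(z,x) \right) = \max_q \Big( \frac12 \sum_{x,y} q_x q_y |G_x - G_y|^2 - \sum_x q_x d(z,x) \Big). $$
This is at most $0$ by \eqref{eq:octopus}, so we take $G_z$ to be a minimizer.

(iii) Extend the real-valued map $G_x = 0$, $G_y = \sqrt{d(x,y)}$. By Lemma \ref{lem:one}(i), $d(x,y)/2 \leq n\var_\nu(G) \leq \tau H/4$.
\end{proof}

In the next lemma it is important that $h$ may depend on $B$.

\begin{lemma} \label{lem:sample}
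Let $B$ be a uniformly random subset of $X$ of size $\epsilon n \geq 1$. There is a random variable $Y(B)$ with $\ep Y \leq C \epsilon^{1/3} \tau H/\Lambda$ such that every real Lipschitz function $h$ on $X$ satisfies
$$ \sum_{x \in B} h_x^2 \leq C \epsilon^{1/9} \sum_{x \in X} h_x^2 + Y(B). $$
\end{lemma}
\begin{proof}
Let $\delta = \epsilon^{1/3}$, and for $j \geq 0$ let $\gamma_j = 2^{-j}\delta$ and $t_j = \tau/(\Lambda \gamma_j^2)$. For $x \in B$, let $t(x)$ be the least $t_j$ with $U_{t_j} \one_B(x) \leq 10\delta$. It exists because $U_t \one_B \to \epsilon$ as $t \to \infty$.

By Lemma \ref{lem:one}(iv), the weights $w_y = (U_{t_j}(x,y) - 2/n)_+$ are at most $4\gamma_j$. So for $x \in B$ we have $U_{t_j}\one_B(x) \leq 6\delta + W$, where $W = \sum_{y \in B \setminus \{x\}} w_y$ has mean at most $\epsilon$ given $x \in B$. Exponential moments of a sum sampled without replacement are at most those with replacement \cite[Theorem 4]{hoeffding}. Hence $\ep( e^{W/(4\gamma_j)} \mid x \in B) \leq e^{2\delta/(4\gamma_j)}$, and
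\begin{equation} \label{eq:tail}
\pr( t(x) > t_j \mid x \in B) \leq \pr( W > 4\delta \mid x \in B) \leq \exp(-2^{j-1}).
\end{equation}
Define $\TT h(x) = U_{t(x)/2} h(x)$ for $x \in B$, and
$$ Y(B) = 2 \sum_{x \in B} \sum_{y} U_{t(x)/2}(x,y) d(x,y). $$
By Jensen's inequality, $\sum_B h^2 \leq 2 \sum_B (\TT h)^2 + Y(B)$. By \eqref{eq:tail} and Lemma \ref{lem:oct}(i), $\ep Y \leq C\epsilon t_0 H = C \epsilon^{1/3} \tau H/\Lambda$.

It remains to show that $\|\TT\|^2 \leq C\delta^{1/3}$, with norms taken in counting measure. We use the classical $\TT\TT^*$ method for linearized maximal operators. If $s \leq t$, the sum of independent exponentials with means $s/2$ and $t/2$ has density at most $(4/t)e^{-r/t}$ at $r$. So $U_{s/2} U_{t/2} \leq 4U_t$ entrywise. For $v \geq 0$ supported on $B$, H\"older's inequality and the choice of $t(x)$ give
$$ \|\TT^* v\|_2^2 \leq 8 \sum_{x \in B} v(x) U_{t(x)} v(x) \leq 8 (10\delta)^{1/3} \sum_{x \in B} v(x) \Big( \sup_t P_t (v^{3/2})(x) \Big)^{2/3}. $$
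The maximal theorem for symmetric Markov semigroups \cite[Chapter III]{stein} states that $\| \sup_t |P_t g| \|_{4/3} \leq C \|g\|_{4/3}$. With Cauchy--Schwarz, it bounds the last sum by $C\|v\|_2^2$. Since $\TT$ has non-negative entries, this suffices.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ex}}

\begin{proof}[Proof of the lower bound]
We show that $\Ent_\mu(f) \leq C\tau H$. Write $\pr_f = f\mu$. For $B \subseteq X$ of size $m$, a colouring $\omega$ of $X \setminus B$ and a colour $i$, let
$$ u_x(\omega,i) = \pr_f(\sigma_x = i \mid \omega), \qquad x \in B. $$
Let $\theta(\omega,i)$ be the proportion of $B$ having colour $i$, which $\omega$ determines. It equals both $\mu(\sigma_x = i \mid \omega)$ and the average of $u_x(\omega,i)$ over $B$. Revealing the sites in uniformly random order, the chain rule gives
\begin{equation} \label{eq:chain}
\Ent_\mu(f) = \sum_{m=1}^n \frac{\ep J(B_m)}{m}, \qquad J(B) = \sum_{\omega,i \,:\, \theta > 0} \pr_f(\omega) \sum_{x \in B} A(u_x,\theta),
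\end{equation}
where $B_m$ is uniform of size $m$. For $x,y \in B$, the triangle inequality in $L^2(\mu)$ on each event $\{\omega, \sigma_x = i\}$ gives
\begin{equation} \label{eq:hell}
\pr_f(\omega) \sum_i \left( \sqrt{u_x} - \sqrt{u_y} \right)^2 \leq \mu \Big[ \one_\omega \big( \sqrt{f(\sigma^{xy})} - \sqrt{f(\sigma)} \big)^2 \Big].
\end{equation}
Split $J = J_1 + J_2$, where $J_1$ contains the pairs $(\omega,i)$ with $\theta \geq p^2$.

{\em The term $J_1$.} On these pairs let $\tilde u_x = (u_x + \theta)/2 \in [p^3,1]$. By \eqref{eq:hell}, the map $x \mapsto (\sqrt{\tilde u_x(\omega,i)})_{\omega,i}$ is Lipschitz on $B$, for the Euclidean norm with weights $\pr_f(\omega)$. Extending it by Lemma \ref{lem:oct}(ii) defines $\tilde u_x(\omega,i) \in [p^3,1]$ for all $x \in X$. Put
$$ h_x = \Big( \sum_{\omega,i} \pr_f(\omega) \, A \big( \tilde u_x(\omega,i), \nu(\tilde u(\omega,i)) \big) \Big)^{1/2}. $$
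Since $\theta$ is the average of $\tilde u$ over $B$, \eqref{eq:half} and \eqref{eq:min} give $J_1(B) \leq 8\sum_B h^2$. Lemma \ref{lem:one}(iii) and the Lipschitz property give $\sum_X h^2 \leq C\tau H$.

For $r \neq 1$, the squared derivative of $r \mapsto \sqrt{A(r^2,1)}$ is $4r^2 (\log r)^2/A(r^2,1) \leq C(1 + \log_+ r)$. This is at most $C\Lambda$ for $r \leq p^{-3/2}$. By homogeneity of $A$ and the triangle inequality, $h/\sqrt{C\Lambda}$ is Lipschitz. Lemma \ref{lem:sample} now gives
\begin{equation} \label{eq:J1}
\ep J_1(B_m) \leq C (m/n)^{1/9} \tau H.
\end{equation}

{\em The term $J_2$.} For $x \neq y$ in $B$ we have $(\sqrt{u_x} + \sqrt{u_y})^2 \leq 2m\theta$. So by \eqref{eq:half},
$$ \sum_{x \in B} A(u_x,\theta) \leq \frac{1}{2m\theta} \sum_{x,y \in B} (u_x - u_y)^2 \leq \sum_{x,y \in B} \left( \sqrt{u_x} - \sqrt{u_y} \right)^2. $$
Only those $\omega$ for which some colour has proportion in $(0,p^2)$ contribute. This requires $p^2 m > 1$, so $m \geq 5$ and there are at most $1/p < \sqrt m$ colours. Fix $\sigma$ and $x \neq y$. Given $x,y \in B_m$, the count of any colour in $B_m$ has mean at least $(m-2)p \geq 3mp/5$, while $p^2 m \leq mp/2$. By the Chernoff bound, again valid by \cite{hoeffding}, the count is below $p^2 m$ with probability at most $e^{-mp/120} \leq e^{-\sqrt m/120}$. Using \eqref{eq:hell} and Lemma \ref{lem:oct}(iii),
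\begin{equation} \label{eq:J2}
\ep J_2(B_m) \leq m^{5/2} e^{-\sqrt m/120} \tau H.
\end{equation}
Substituting \eqref{eq:J1} and \eqref{eq:J2} in \eqref{eq:chain}, both sums are at most $C\tau H$.
\end{proof}

\begin{proof}[Proof of the upper bound]
Take $u$ as in the definition of $\rho_k(Q)$, scaled so that $\nu(u) = p$. Then $q = (u+p)/2$ takes values in $(0,3/4]$ and sums to $k$. There are positive $z_x$ such that the random $k$-subset $S$ with law proportional to $\prod_{x \in S} z_x$ has inclusion probabilities $q_x$ \cite{cdl}. Let $f$ be the density under which a fixed rarest colour occupies $S$ and the other colours are uniformly arranged.

By Maclaurin's inequality, $\prod_{x \in S} (q_x/p)$ has mean at most $1$ for a uniform $k$-subset. So \eqref{eq:var} and \eqref{eq:half} give
$$ \Ent_\mu(f) \geq \sum_x q_x \log(q_x/p) = n \Ent_\nu(q) \geq n \Ent_\nu(u)/8. $$
For $x \neq y$, Newton's inequalities give $q_{xy} := \pr(x,y \in S) \leq q_x q_y$, so $q_x - q_{xy} \geq q_x/4$. Given that exactly one of $x,y$ lies in $S$, the law of the rest of $S$ does not depend on which. Therefore
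$$ d(x,y) = 2 \left( \sqrt{q_x - q_{xy}} - \sqrt{q_y - q_{xy}} \right)^2 \leq 8 \left( \sqrt{q_x} - \sqrt{q_y} \right)^2 \leq 4 \left( \sqrt{u(x)} - \sqrt{u(y)} \right)^2. $$
Thus $H/4 \leq 2n\DD(\sqrt u)$, and $\rho_{\rm EX}(\kappa) \leq 16 \DD(\sqrt u)/\Ent_\nu(u)$.
\end{proof}

\end{document}
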